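\documentclass[10pt]{article}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\ff}{\mathfrak f}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfp}{\mathsf p}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Pleijel nodal domain theorem on singular sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

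\begin{abstract}
We show that the Pleijel theorem holds on every closed real-analytic sub-Riemannian manifold of dimension at least two, whatever its singularities. We also treat Dirichlet and Neumann eigenfunctions of domains. For strongly degenerate Baouendi--Grushin operators the same method answers a question of Frank and Helffer: the Pleijel theorem remains true, but the Euclidean constant does not, and no constant smaller than one works for all exponents.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of a second order operator $L$ with discrete spectrum. The nodal domains of a real eigenfunction $u$ are the connected components of $\{u\ne0\}$. We write $\nu_k$ for the supremum of their number over the eigenfunctions of $\lambda_k$.

For the Laplacian, Courant \cite{Co} proved that $\nu_k\le k$. Pleijel \cite{Pl} in the plane, and B\'erard and Meyer \cite{BM} on compact Riemannian manifolds of dimension at least two, proved that
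\begin{equation}\label{eq:pleijel}
\limsup_{k\to\infty}\frac{\nu_k}{k}<1 .
\end{equation}
We say that the \emph{Pleijel theorem holds} for $L$ if \eqref{eq:pleijel} is true. Our aim is to prove it for sub-Laplacians that are \emph{singular}, or non-equiregular. This means that the dimension spanned by the brackets up to a given length may change from point to point, as it does in the Grushin and Martinet examples.

\medskip
We first describe the setting; details are in Section \ref{sec:pre}. Let $M$ be a closed connected manifold of dimension $n$ with a smooth positive measure $\mu$. Let $X=(X_1,\dots,X_m)$ be smooth vector fields whose brackets of length at most $s$ span every tangent space. We denote by $\sfd$ the Carnot--Carath\'eodory distance and by $B(x,r)$ its balls. On a non-empty open set $\Omega\subset M$ we consider $L=\sum_iX_i^*X_i$ with Dirichlet or Neumann conditions. This includes bounded open subsets of $\R^n$ with fields satisfying H\"ormander's condition near $\overline\Omega$: embed $\overline\Omega$ in a torus, cut off the fields, and add fields that vanish near $\overline\Omega$.

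We call $\Omega$ \emph{tight} if for every $\eps>0$ there is a compact set $K\subset\Omega$ such that
\begin{equation}\label{eq:tight}
\int_{\Omega\setminus K}\frac{d\mu(x)}{\mu(B(x,r))}\le\eps\int_\Omega\frac{d\mu(x)}{\mu(B(x,r))}\qquad\text{for all small }r>0 .
\end{equation}
The integrand is comparable to the density of states at energy $r^{-2}$ (see \cite{FP}), so \eqref{eq:tight} says that the spectrum does not concentrate at $\partial\Omega$. It may still concentrate on the singular set inside $\Omega$.

\begin{theorem}[Pleijel theorem in the singular case]\label{thm:main}
Let $n\ge2$ and let $\Omega\subset M$ be a tight open set. Suppose that $X_1,\dots,X_m$ are real-analytic in $\Omega$, for some analytic structure compatible with the smooth one. Then \eqref{eq:pleijel} holds for the Dirichlet eigenfunctions of $\Omega$. If $\Omega$ is also a uniform domain, then \eqref{eq:pleijel} holds for its Neumann eigenfunctions.
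\end{theorem}

The choice $\Omega=M$ is always tight, which gives the following.

\begin{cor}\label{cor:closed}
The Pleijel theorem holds on every closed connected real-analytic sub-Riemannian manifold of dimension at least two, for every smooth positive measure.
\end{cor}

Courant's bound for sub-Laplacians is due to Eswarathasan and Letrouit \cite{EL}; see also \cite{FH1}. It holds in the analytic category without equiregularity, and Corollary \ref{cor:closed} shows that it is attained only finitely often there. The study of \eqref{eq:pleijel} was started by Frank and Helffer \cite{FH1}. For equiregular structures they reduced it to an inequality between the Faber--Krahn and Weyl constants of Carnot groups. They verified this inequality on all but four products of a Heisenberg group with a Euclidean space, and Qiu \cite{Qi} did so on all but four $H$-type groups. On Heisenberg groups it follows from Pansu's conjecture, a proof of which is announced in \cite{CKL}. Coarse nodal counts are studied in \cite{SS}.

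In the singular case the closest result is \cite{FH2}. It concerns the Baouendi--Grushin operator
\[
L_\alpha=-\Delta_x-|x|^{2\alpha}\Delta_y,\qquad (x,y)\in\R^{n_1}\times\R^{n_2},\quad n_1,n_2\ge1,
\]
which degenerates on $\Sigma=\{x=0\}$. On bounded open sets that meet $\Sigma$, Frank and Helffer obtain \eqref{eq:pleijel} with Pleijel's Euclidean constant when $\alpha<n_1/n_2$. In that range the singular set carries a negligible part of the spectrum. They ask whether the theorem, and the constant, survive for $\alpha\ge n_1/n_2$. We answer this for all real exponents.

\begin{theorem}[Strongly degenerate Baouendi--Grushin operators]\label{thm:grushin}
Consider $L_\alpha$ with Dirichlet conditions on a bounded open set $\Omega$, for a real $\alpha\ge n_1/n_2$.
\begin{enumerate}[label=(\roman*)]
\item If $\Omega$ meets $\Sigma$ and $\partial\Omega\cap\Sigma$ has measure zero in $\Sigma$, then \eqref{eq:pleijel} holds.
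\item If $n_2=1$ and $\Omega=\{|x|<1\}\times(0,\pi)$, then $\limsup_k\nu_k/k$ tends to $1$ as $\alpha\to\infty$.
\item If $\alpha>n_1/n_2$, there is a bounded open set $\Omega$ with $\limsup_k\nu_k/k=\infty$.
\end{enumerate}
\end{theorem}

By (ii), the Euclidean constant fails for large $\alpha$ in every dimension. Taking $\alpha$ even, we also see that no bound smaller than one and depending only on $n$ can hold in Theorem \ref{thm:main}. By (iii), tightness cannot be omitted from that theorem.

\medskip
Our starting point is the method of De Ponti, Farinelli and Violo \cite{DFV} for RCD spaces. They compare the space with its model only on a good region. On the remaining bad set, which contains the boundary and the singularities, they use only the doubling and Poincar\'e inequalities. For the Neumann problem they obtain these inequalities by treating a uniform domain as a metric measure space. We follow this plan, with Carnot groups as models and with a good region that depends on the wavelength.

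The new difficulty is that the bad set is not negligible. It can carry almost all of the spectrum, so we cannot afford to lose any constant there. We therefore use only the min-max principle on the bad set, and show that each good region forces a deficit of at least one nodal domain. These deficits add up. Cutting out good regions of $D$ wavelengths raises the energy by a relative amount $e^{-cD}$, while the number of such regions is at least $D^{-C}k$. For large $D$ the gain exceeds the loss.

\medskip
The proof has three ingredients. Section \ref{sec:carnot} shows that functions with disjoint supports cannot fill the spectrum of a Carnot group. This replaces the Faber--Krahn inequality; it rests on unique continuation and involves no sharp constants. Section \ref{sec:cells} turns this into a local deficit, using cut-offs of nodal domains as in L\'ena \cite{Le} and exponential weights in the manner of Agmon. Section \ref{sec:cones} shows that the blow-ups of $M$ have a limiting distribution, and deduces the regularity of the counting function that we need. Weyl laws for classes of singular structures are proved in \cite{CHT}.

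Analyticity of $X$ is used only for the existence of that limiting distribution, Theorem \ref{thm:cones}(i). Theorem \ref{thm:main} therefore holds for every smooth structure with this property. We do not know whether it holds for all smooth structures. Our proof gives no explicit value for the gap in \eqref{eq:pleijel}.

\section{Preliminaries}\label{sec:pre}

\subsection{Structures and nodal domains}

All functions are real. A \emph{structure} on a manifold $O$ is a pair $(Y,\mu)$, where $Y=(Y_1,\dots,Y_m)$ are smooth vector fields and $\mu$ is a smooth positive measure. Its energy is $\E(f)=\int|Yf|^2d\mu$ and its operator is $L=\sum Y_i^*Y_i$. The space $H^1(O)$ consists of the $f\in L^2$ with $Yf\in L^2$, with $\|f\|_{H^1}^2=\|f\|^2+\E(f)$. The closure of $C_c^\infty(O)$ in it is $H^1_0(O)$. These are the Neumann and Dirichlet form domains.

Under H\"ormander's condition, solutions of $Lu=\lambda u$ are smooth. Moreover, for each compact set $K$ there are $\epsilon,C>0$ such that
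\begin{equation}\label{eq:subell}
\|f\|_{W^{\epsilon,2}}\le C\|f\|_{H^1}\qquad\text{for all $f$ supported in $K$}.
\end{equation}
The same constants work for all structures in a $C^\infty$-neighbourhood of the given one \cite{Ho,St}.

\begin{lemma}\label{lem:nodal}
Let $u\in C^\infty(O)$ solve $Lu=\lambda u$, let $A$ be a union of nodal domains of $u$, and put $u_A=u\one_A$. For every compactly supported Lipschitz function $\psi$,
\begin{equation}\label{eq:gs}
\E(\psi u_A)=\lambda\int_A\psi^2u^2\,d\mu+\int_A|Y\psi|^2u^2\,d\mu .
\end{equation}
If $u$ is a Dirichlet or Neumann eigenfunction of $\Omega\subset M$ and $A$ is one of its nodal domains, then $u_A$ lies in the form domain and \eqref{eq:gs} holds for every $\psi\in C^\infty(M)$.
\end{lemma}

\begin{proof}
The function $u_A$ is locally Lipschitz and $Yu_A=\one_AYu$ a.e. This gives $u_A\in H^1(\Omega)$ in the Neumann case. In the Dirichlet case $u_A\in H_0^1(\Omega)$ by \cite[Theorem 2.2]{FH1}. Testing the equation with $\psi^2u_A$ gives \eqref{eq:gs}.
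\end{proof}

\subsection{Scaling maps and heat kernels}

Let $\ff$ be the free nilpotent Lie algebra of step $s$ on generators $e_1,\dots,e_m$. Complete them to a basis $(e_a)$ of iterated brackets, of lengths $d_a$, and declare it orthonormal. Let $X_a$ be the corresponding brackets of the $X_i$. For $r>0$ define a linear map $\beta_r$ from $\ff$ to vector fields by $\beta_r(e_a)=r^{d_a}X_a$, and put
\[
\hh(x,r)=\{v\in\ff:\beta_r(v)(x)=0\},\qquad
\Lambda(x,r)^2=\sum_{a_1<\dots<a_n}\mu_x\big(\beta_r(e_{a_1}),\dots,\beta_r(e_{a_n})\big)^2 .
\]
Thus $\hh(x,r)$ is a point of the compact Grassmannian $\Gr$ of subspaces of codimension $n$ in $\ff$.

The next theorem is due to Nagel, Stein and Wainger \cite{NSW}. For this formulation see \cite[Section 7.1]{StS} and \cite[Section 3.3]{St}.

\begin{theorem}\label{thm:nsw}
There is $r_0>0$ such that the following hold uniformly for $x\in M$ and $0<r\le r_0$.
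\begin{enumerate}[label=(\roman*)]
\item $\Lambda(x,r)$ is comparable to $\mu(B(x,r))$. In particular $\mu$ is doubling.
\item $\sfd(x,e^{\beta_r(v)}x)\le Cr|v|^{1/s}$ for $|v|\le1$.
\item There is an embedding $\Phi_{x,r}$ of the unit ball $\mathbb B\subset\R^n$ into $M$ with $\Phi_{x,r}(0)=x$ and the following properties. The fields $\Phi_{x,r}^*\beta_r(e_a)$ and the density of $\Phi_{x,r}^*\mu/\Lambda(x,r)$ are bounded in every $C^l(\mathbb B)$. This density, and the largest determinant of $n$ of these fields, are bounded away from zero.
\end{enumerate}
\end{theorem}

A domain $\Omega$ is \emph{uniform} if, for some $C$, any $x,y\in\Omega$ are joined by a curve in $\Omega$ of length at most $C\sfd(x,y)$, each point $z$ of which cuts off an end of length at most $C\sfd(z,\partial\Omega)$.

The space $(M,\sfd,\mu)$ satisfies a Poincar\'e inequality \cite{Je}. A uniform domain, viewed as a metric measure space, inherits both the doubling and the Poincar\'e inequality (see \cite{BS}, \cite{GS} and \cite[Section 3]{DFV}). These two inequalities imply the parabolic Harnack inequality \cite{Stu}. Let $\sfp_t$ be the Dirichlet heat kernel of any open set $\Omega$, or the Neumann heat kernel of a uniform domain. Using domain monotonicity in the first case, we get for $r\le r_0$
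\begin{equation}\label{eq:diag}
\Lambda(x,r)\,\sfp_{r^2}(x,x)\le C,\qquad x\in\Omega .
\end{equation}
If $B(x,2r)\subset\Omega$ and $y,z\in B(x,r/2)$, we also have, for some $\sigma>0$,
\begin{equation}\label{eq:holder}
\Lambda(x,r)\,|\sfp_{r^2}(y,z)-\sfp_{r^2}(x,x)|\le C\Big(\frac{\sfd(x,y)+\sfd(x,z)}r\Big)^\sigma .
\end{equation}
By \eqref{eq:diag} the spectrum is discrete. We write $N(\lambda)=\#\{k:\lambda_k\le\lambda\}$.

\subsection{Carnot groups}\label{sec:groups}

We identify a Carnot group $G$ with $\R^n$ by graded exponential coordinates, of weights $1=w_1\le\dots\le w_n=:w$. The dilations are $\delta_r$, the Haar measure is $dx$, and $Q=\sum w_i$. Note that
\begin{equation}\label{eq:Qw}
Q>w\qquad\text{when }n\ge2 .
\end{equation}
Let $Z_i$ be the left-invariant field equal to $\partial_i$ at $0$, and let $|x|_G$ be a homogeneous gauge that is smooth away from $0$. The group comes with left-invariant fields $\widehat X_1,\dots,\widehat X_m$ spanning its first layer. The heat kernel of $(\widehat X,dx)$ is a Schwartz function \cite{FS}. Hence the projection $\Pi_E=\one_{[0,E]}(L)$ is convolution with some $k_E\in L^2$. By scaling, $\|k_E\|^2=WE^{Q/2}$ for a constant $W>0$.

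We use three classical results.

\begin{itemize}
\item \emph{Weyl law} \cite{Me}. An open coordinate cube of volume one has $(W+o(1))E^{Q/2}$ Dirichlet eigenvalues below $E$, as $E\to\infty$.
\item \emph{Unique continuation} \cite[Corollaire 4.1]{Bo}. A solution of $Lu=u$ on a connected open subset of $G$ that vanishes on a non-empty open set vanishes identically.
\item \emph{Nilpotent approximation} \cite{Me,Be}. A H\"ormander structure $(Y,\mu)$ in dimension $n$ is equiregular near each point of a dense open set. At such a point there is a centred chart, with values in an $n$-dimensional Carnot group, in which
\begin{equation}\label{eq:nilp}
Y_j=\widehat X_j+\sum_ib_{ji}Z_i,\qquad \mu=h\,dx,
\end{equation}
and each $b_{ji}$ vanishes at $0$ to weighted order at least $w_i$.
\end{itemize}

\section{Disjointly supported functions on Carnot groups}\label{sec:carnot}

Throughout this section $G$ is a Carnot group of dimension $n\ge2$. For a compact set $K\subset G$, let $\cP(K,E)$ be the supremum of the cardinalities of families of non-zero $f_i\in H^1(G)$ that vanish outside $K$ and satisfy
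\[
f_if_j=0\quad\text{a.e. for }i\ne j,\qquad \E(f_i)\le E\|f_i\|^2 .
\]
We show that this number falls short of the Weyl count by a fixed factor.

\begin{theorem}[Packing gap]\label{thm:pack}
There is $\theta<1$, depending only on $(G,\widehat X)$, such that for every compact $K$ and every $E>0$
\[
\limsup_{\ell\to\infty}\ell^{-Q}\,\cP(\delta_\ell K,E)\le\theta\,W|K|E^{Q/2}.
\]
\end{theorem}

The proof compares two facts about a ball of radius $R$. A spectral window of width $t$ holds about $tR^Q$ states there, but a single function on the ball has weight at most $CtR^w$ in that window. On the other hand, the approximate solutions that can be built from the $f_i$ are all close, on the ball, to multiples of a single function. The first fact is a commutator estimate in the spirit of Kato \cite{Ka}.

\begin{lemma}\label{lem:kato}
There is $C_0$ with the following property. If $g\in L^2(G)$ is supported in a ball of radius $R\ge1$ and $J\subset[\frac12,2]$ is an interval, then $\|\one_J(L)g\|^2\le C_0R^w|J|\,\|g\|^2$.
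\end{lemma}

\begin{proof}
We may assume that $g\in C_c^\infty(B(0,R))$. The unitary group $U_\tau g=e^{Q\tau/2}g\circ\delta_{e^\tau}$ has generator
\[
\mathcal Dg=\sum_iZ_i(q_ig)-\tfrac Q2g,
\]
where $q_i$ is a homogeneous polynomial of degree $w_i$. With $E=e^{-2\tau}$ we have $U_\tau^{-1}\Pi_1U_\tau=\Pi_E$, so that
\[
\frac d{d\tau}\|\Pi_Eg\|^2=\frac d{d\tau}\|\Pi_1U_\tau g\|^2=2\langle\Pi_Eg,\mathcal Dg\rangle .
\]
For $E\le2$ the operators $Z_i\Pi_E=(Z_ie^{-L})(e^L\Pi_E)$ are uniformly bounded. Also $\|q_ig\|\le CR^w\|g\|$. Integrating by parts, we find that $E\mapsto\|\Pi_Eg\|^2$ has Lipschitz constant at most $CR^w\|g\|^2$ on $[\frac14,2]$.
\end{proof}

For the second fact, put $T=(L-1)(L+1)^{-1}$. This operator is bounded on $H^1(G)$, and
\begin{equation}\label{eq:T}
\langle Tf,\varphi\rangle_{H^1}=\E(f,\varphi)-\langle f,\varphi\rangle,\qquad
\|Tf\|^2_{H^1}\le\langle|L-1|f,f\rangle .
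\end{equation}

\begin{lemma}[Local rank one]\label{lem:rank}
Let $R,\eta>0$, and let $B\subset B^*$ be concentric balls of radii $R$ and $2R$. There is $C=C(R,\eta)$ with the following property. Let $V\subset H^1(G)$ be a finite-dimensional space such that
\begin{equation}\label{eq:wr}
f\,\widehat Xf'=f'\,\widehat Xf\quad\text{a.e.,}\qquad\text{for all }f,f'\in V .
\end{equation}
Then there is $g\in L^2(B)$ with $\|g\|\le1$ such that, for all $f\in V$,
\[
\|f\|^2_{L^2(B)}\le\langle f,g\rangle^2+\eta\|f\|^2_{H^1(B^*)}+C\|Tf\|^2_{H^1(B^*)} .
\]
\end{lemma}

\begin{proof}
By left invariance we may fix the centre of the balls. Consider the quadratic forms
\[
\mathsf a(f)=\|f\|^2_{L^2(B)},\qquad \mathsf b(f)=\eta\|f\|^2_{H^1(B^*)}+C\|Tf\|^2_{H^1(B^*)} .
\]
We claim that, for $C$ large, there is no two-dimensional space satisfying \eqref{eq:wr} on which $\mathsf a-\mathsf b$ is positive definite.

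Otherwise, for each $C=j$ choose such a space and a basis $f_j,f_j'$ of it that is orthonormal in $L^2(B)$. These functions are bounded in $H^1(B^*)$, and $Tf_j,Tf_j'\to0$ in $H^1(B^*)$. Along a subsequence they converge to some $f,f'$, weakly in $H^1(B^*)$ and, by \eqref{eq:subell}, strongly in $L^2_{\rm loc}(B^*)$. The limits are orthonormal in $L^2(B)$ and satisfy $f\widehat Xf'=f'\widehat Xf$. By \eqref{eq:T} both solve $Lu=u$ in $B^*$, so they are smooth.

On a small ball where $f\ne0$, the ratio $f'/f$ is annihilated by the $\widehat X_i$. It is therefore a constant $c$. Unique continuation gives $f'=cf$ on $B^*$, which contradicts orthonormality. This proves the claim.

Since $\mathsf a$ vanishes on the null space of $\mathsf b$, we can diagonalize $\mathsf a$ with respect to $\mathsf b$ on $V$. By the claim, at most one eigenvalue exceeds $1$. If none does, take $g=0$. Otherwise let $f_0$ be a corresponding eigenvector with $\mathsf a(f_0)=1$, and take $g=\one_Bf_0$. Write $f=cf_0+f_1$, with $f_1$ orthogonal to $f_0$ for both forms. Then $c=\langle f,g\rangle$ and $\mathsf a(f)=c^2+\mathsf a(f_1)\le c^2+\mathsf b(f)$.
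\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pack}]
By scaling we may take $E=1$. Put $U=\delta_\ell K$, and let $V$ be the span of a finite family as in the definition of $\cP(U,1)$. The horizontal gradient of a function vanishes a.e.\ on its zero set. Hence $V$ satisfies \eqref{eq:wr}, and $\E(f)\le\|f\|^2$ on $V$. We will choose $R\ge1$ and then $t>0$, both depending only on $(G,\widehat X)$.

\smallskip
\noindent\textsc{Step 1: summing the local estimates.}
Let $\{x_a\}$ be a maximal $R$-separated subset of $U$. It has at most $CR^{-Q}|U^R|$ points, where $U^R$ is the $R$-neighbourhood of $U$. The balls $B(x_a,R)$ cover $U$, and the balls $B(x_a,2R)$ overlap at most $c_0=5^Q$ times.

Apply Lemma \ref{lem:rank} on each ball with $\eta=1/(4c_0)$, and call $g_a$ the resulting functions. The map $Sf=(\langle f,g_a\rangle)_a$ satisfies $\|Sf\|^2\le c_0\|f\|^2$ on $L^2(G)$. We sum over $a$, using \eqref{eq:T} and $\|f\|_{H^1}^2\le2\|f\|^2$, and obtain
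\begin{equation}\label{eq:sum}
\|f\|^2\le2\|Sf\|^2+C_1\langle|L-1|f,f\rangle,\qquad f\in V,
\end{equation}
where $C_1$ depends on $R$.

\smallskip
\noindent\textsc{Step 2: removing a small subspace.}
Fix $t>0$ with $32c_0t\le1$ and $8(c_0+C_1)t<1$. Let $\Pi$ be the spectral projection of $L$ on the interval $(1-t,1+32c_0t]$. The operator $\Pi S^*S\Pi$ has trace $\sum_a\|\Pi g_a\|^2$. Let $V_0$ consist of the $f\in V$ orthogonal to all its eigenvectors with eigenvalue greater than $1/16$. Then $\|S\Pi f\|^2\le\|f\|^2/16$ on $V_0$. By Lemma \ref{lem:kato},
\[
\dim V-\dim V_0\le16\sum_a\|\Pi g_a\|^2\le C_2R^{w-Q}\,t\,|U^R| ,
\]
where $C_2$ does not depend on $R$ or $t$. Using \eqref{eq:Qw}, we choose $R$ so that $C_2R^{w-Q}\le W/2$.

\smallskip
\noindent\textsc{Step 3: lowering the energy.}
We claim that $\|\Pi_{1-t}f\|^2>t$ for every unit vector $f\in V_0$. If not, then $\langle(1-L)_+f,f\rangle\le2t$. Since $\E(f)\le1$, we also have $\langle(L-1)_+f,f\rangle\le2t$. Therefore
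\[
\langle|L-1|f,f\rangle\le4t,\qquad\|f-\Pi f\|^2\le t+\frac1{16c_0}.
\]
Now \eqref{eq:sum} gives
\[
1\le4\|S\Pi f\|^2+4c_0\|f-\Pi f\|^2+4C_1t\le\tfrac12+4(c_0+C_1)t<1,
\]
a contradiction.

\smallskip
\noindent\textsc{Step 4: counting.}
We finish with Landau's trace argument \cite{La}. The operator $H=\one_U\Pi_{1-t}\one_U$ satisfies $0\le H\le1$. By Step 3 it has at least $\dim V_0$ eigenvalues greater than $t$. Since $\one_{(t,1]}(x)\le x+x(1-x)/t$ on $[0,1]$,
\[
\dim V_0\le\Tr H+t^{-1}\Tr(H-H^2).
\]
Here $\Tr H=W(1-t)^{Q/2}|U|\le W(1-t)|U|$. By dominated convergence,
\[
\Tr(H-H^2)=\int_Gk_{1-t}(z)^2\,\big|\{y\in U:yz\notin U\}\big|\,dz=o(\ell^Q).
\]
Finally $\ell^{-Q}|U^R|\to|K|$, because $K$ is compact. Together with Step 2 this proves the theorem with $\theta=1-t/2$.
\end{proof}

\section{From the packing gap to a local nodal deficit}\label{sec:cells}

We now look for regions that support more test functions than the number of nodal domains lost by cutting them out.

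\begin{definition}[Cells]\label{def:cell}
Let $(Y,\mu)$ be a structure on $O$ and let $\lambda,\eta>0$. A \emph{$(\lambda,\eta)$-cell} in $O$ is a pair $(\chi,F)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\chi:O\to[0,1]$ is smooth and $1-\chi$ has compact support.
\item $F\subset C_c^\infty(O)$ is a finite-dimensional space. Each $f\in F$ is supported in the interior of $\{\chi=0\}$ and satisfies $\E(f)\le\lambda\|f\|^2$.
\item Let $u\in C^\infty(O)$ solve $Lu=\lambda u$. Call a union $A$ of its nodal domains \emph{exceptional} if
\[
\int_A\big(\lambda^{-1}|Y\chi|^2+1-\chi^2\big)u^2\,d\mu>\eta\int_Au^2\,d\mu .
\]
Then every family of pairwise disjoint exceptional sets has fewer than $\dim F$ members.
\end{enumerate}
\end{definition}

The notion is unchanged if $\mu$ is multiplied by a constant, or if $(Y,\lambda)$ is replaced by $(cY,c^2\lambda)$. A cell remains a cell when $O$ or $\eta$ is enlarged. The main result of this section produces cells whose error is smaller than any power of the wavelength.

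\begin{theorem}[Existence of cells]\label{thm:cells}
Let $(Y,\mu)$ be a H\"ormander structure on a non-empty manifold $O$ of dimension at least two, and let $\Gamma>0$. There is $\rho_0>0$ such that the following holds for every $\rho\in(0,\rho_0)$. If $(Y^j,\mu^j)\to(Y,\mu)$ in $C^\infty_{\rm loc}(O)$, then $(Y^j,\mu^j)$ has a $(\rho^{-2},\rho^\Gamma)$-cell in $O$ for all large $j$.
\end{theorem}

We first work near a Carnot group $G$. Any structure on an open subset of $G$ can be written in the form \eqref{eq:nilp}. We say that it is \emph{$\eps$-close to $G$} if the functions $b_{ji}$ and $h-1$, and their derivatives $Z_{i_1}\cdots Z_{i_l}$ of order $l\le1/\eps$, are bounded by $\eps$. This notion is invariant under left translations.

\begin{lemma}\label{lem:cell}
Let $G$ have dimension $n\ge2$. There are $\eps_0,c,D_0>0$ such that, for $D\ge D_0$, every structure that is $\eps_0$-close to $G$ on $O_D=\{|x|_G<2D\}$ has a $(1,8e^{-cD})$-cell in $O_D$.
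\end{lemma}

\begin{proof}
\textsc{Step 1: a tiling.}
Let $\theta$ be given by Theorem \ref{thm:pack}. Choose $\xi\in(0,\frac12)$ with $\theta(1+\xi)^{Q/2}(1+2\xi)^n<1$. For $\ell\ge1$ put
\[
K=\delta_\ell\big([0,1)^n\big),\qquad K'=\delta_\ell\big([-\xi,1+\xi]^n\big).
\]
The quantity $(zx)_i-z_i-x_i$ depends only on coordinates of index less than $i$. Solving for one coordinate at a time, we see that the tiles $zK$, $z\in\delta_\ell\Z^n$, partition $G$. In the same way, each point lies in at most $2^n$ of the sets $zK'$.

Fix a smooth function that equals $1$ on $[0,1]^n$ and is supported in $(-\xi,1+\xi)^n$. By dilating, translating and normalizing it, we obtain functions $\zeta_z$ supported in $zK'$ with $\sum_z\zeta_z^2=1$ and $\sum_z|Z_i\zeta_z|^2\le C\ell^{-2}$. We now fix $\ell$ so large that both of the following hold.
\begin{itemize}
\item $\sum_z|Y\zeta_z|^2\le\xi/2$ wherever all $|b_{ji}|\le1$.
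\item There is a space $F_0\subset C_c^\infty(\operatorname{int}K)$, of dimension $q>p:=\cP(K',1+\xi)$, whose non-zero elements have Rayleigh quotient less than $1$ in $G$.
\end{itemize}
The second is possible by the Weyl law, Theorem \ref{thm:pack} and the choice of $\xi$.

\smallskip
\noindent\textsc{Step 2: stability on one tile.}
Fix a bounded open neighbourhood $K''$ of $K'$. If $\eps_0\le1$ is small enough, every structure that is $\eps_0$-close to $G$ on $K''$ has two properties. First, $\E(f)\le\|f\|^2$ on $F_0$. Second, there are no $p+1$ non-zero Lipschitz functions supported in $K'$, with pairwise zero products, whose Rayleigh quotients are at most $1+\xi$.

The first property is clear. If the second failed for a sequence $\eps_0\to0$, we could normalize the functions in $L^2$ and use \eqref{eq:subell} to pass to strong $L^2$ limits. The limits have norm one and pairwise zero products, and they vanish outside $K'$. By weak lower semicontinuity their energies in $G$ are at most $1+\xi$. This contradicts the definition of $p$.

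\smallskip
\noindent\textsc{Step 3: construction of the cell.}
Choose $b\in(0,\frac14)$ with $p(1+2b)^Q<q$. The functions $Z_i|x|_G$ are bounded on $\{|x|_G\ge1\}$. Hence $|x|_G$ has bounded oscillation on $zK''$, uniformly in $z$.

Call $z$ \emph{inner} if $zK\subset\{|x|_G<D\}$, and \emph{outer} if $zK'$ meets $\{|x|_G\le(1+2b)D\}$. Comparing volumes, we see that the ratio of the numbers of outer and inner indices tends to $(1+2b)^Q$ as $D\to\infty$. Let $F$ be the direct sum of the translates of $F_0$ by the inner indices. For large $D$ we have $zK''\subset O_D$ for all outer $z$, and
\begin{equation}\label{eq:outer}
p\cdot\#\{z\text{ outer}\}<\dim F .
\end{equation}
For large $D$ there is also a smooth $\chi$, with values in $[0,1]$, such that $\chi=0$ on $\{|x|_G\le D\}$, $\chi=1$ on $\{|x|_G\ge(1+b)D\}$ and $|Y\chi|\le1$. Properties (a) and (b) hold.

\smallskip
\noindent\textsc{Step 4: exceptional sets.}
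For $\beta>0$ put $\sigma=e^{-\beta bD}$ and
\[
\psi=\Big(e^{-\beta\,(|x|_G-(1+b)D)_+}-\sigma\Big)_+ .
\]
This function is supported in $\{|x|_G\le(1+2b)D\}$ and satisfies $|Y\psi|\le C\beta(\psi+\sigma)$. We fix $\beta$, independently of $D$, so that $|Y\psi|^2\le\frac\xi4(\psi^2+\sigma^2)$. For large $D$ we have $\sigma\le\frac12$, and then $|Y\chi|^2+1-\chi^2\le8\psi^2$.

Let $A$ be exceptional for $\lambda=1$ and $\eta=8\sigma^2$. Then $\int_A\psi^2u^2>\sigma^2\int_Au^2$. Hence $f=\psi u_A$ is non-zero, and \eqref{eq:gs} gives $\E(f)\le(1+\xi/2)\|f\|^2$. Therefore
\[
\sum_z\E(\zeta_zf)=\E(f)+\int\sum_z|Y\zeta_z|^2f^2\,d\mu\le(1+\xi)\sum_z\|\zeta_zf\|^2 .
\]
So for some outer $z$ the function $\zeta_zf$ is non-zero and has Rayleigh quotient at most $1+\xi$. By Step 2, each $z$ arises in this way from at most $p$ disjoint sets $A$. Now \eqref{eq:outer} gives (c), with $c=2\beta b$.
\end{proof}

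\begin{proof}[Proof of Theorem \ref{thm:cells}]
Take a chart as in \eqref{eq:nilp}, centred at an equiregular point. Pull back $(\rho Y,\mu)$ by $\delta_\rho$ and normalize the measure. The new structure has coefficients $\rho^{1-w_i}b_{ji}\circ\delta_\rho$ and density $h\circ\delta_\rho/h(0)$.

Put $D=\rho^{-1/(2w)}$. For small $\rho$ the set $\delta_\rho O_D$ is relatively compact in the chart. A left-invariant derivative of $b_{ji}$ of weighted order $l$ is $O(|x|_G^{(w_i-l)_+})$. So on $O_D$ the same derivative of the new coefficient is
\[
O\big(\rho^{1-w_i+l}(\rho D)^{(w_i-l)_+}\big)=O(\rho D^w)=O(\rho^{1/2}).
\]
The new density minus one, and each of its derivatives, are $O(\rho D)$.

Thus, for small $\rho$, the rescaled structure is $\eps_0/2$-close to $G$ on $O_D$. We may also assume that $D\ge D_0$ and $8e^{-cD}\le\rho^\Gamma$. For such a fixed $\rho$, the same rescaling of $(Y^j,\mu^j)$ is $\eps_0$-close to $G$ for large $j$. Lemma \ref{lem:cell} gives the cell.
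\end{proof}

\section{Distribution of tangent cones}\label{sec:cones}

We return to the setting of Theorem \ref{thm:main}, with either boundary condition. Put
\[
I(r)=\int_\Omega\frac{d\mu(x)}{\Lambda(x,r)} .
\]
Let $\pi_r$ be the probability measure on $\Gr$ obtained by pushing forward $\one_\Omega\,d\mu(x)/(I(r)\Lambda(x,r))$ under the map $x\mapsto\hh(x,r)$. By Theorem \ref{thm:nsw}(i), we may replace $\mu(B(x,r))$ by $\Lambda(x,r)$ in the definition of tightness.

\begin{theorem}\label{thm:cones}
Under the assumptions of Theorem \ref{thm:main}:
\begin{enumerate}[label=(\roman*)]
\item $\pi_r$ converges weakly to a probability measure $\pi$ as $r\to0$;
\item there is $\gamma>0$ such that $I(\rho r)/I(r)\to\rho^{-\gamma}$ as $r\to0$, for every $\rho>0$;
\item $N(r^{-2})/I(r)$ has a finite positive limit as $r\to0$.
\end{enumerate}
\end{theorem}

We need to describe blow-ups with moving base points. Their parametrization by limits of $\hh(x,r)$ comes from \cite{AMY,Mo} and goes back to Helffer and Nourrigat \cite{HN}. We prove the smooth convergence that we use.

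Let $\hh\in\Gr$ be a subalgebra. Its \emph{cone} is the coset space $C_\hh=\exp(\hh)\backslash\exp(\ff)$, with base point $o$. Let $Y(v)$ be the field generating right multiplication by $\exp(\tau v)$, and let $Y=(Y(e_1),\dots,Y(e_m))$. Let $\mu_\hh$ be the invariant measure, normalized so that the quantity $\Lambda(o,1)$ of $(Y,\mu_\hh)$ equals $1$. For each $\hh$ we fix unit vectors $v_1,\dots,v_n$ such that
\[
t\mapsto o\exp(t_1v_1)\cdots\exp(t_nv_n)
\]
is a diffeomorphism from $\R^n$ onto $C_\hh$ (see \cite[Theorem 1.2.12]{CG}). We use it to identify the two spaces.

\begin{lemma}[Blow-up]\label{lem:blow}
Let $x_j\in M$ and $r_j\to0$, and suppose that $\hh(x_j,r_j)\to\hh$. Then $\hh$ is a subalgebra. Define $\Psi_j:C_\hh\to M$ by
\[
\Psi_j(t)=e^{t_n\beta_{r_j}(v_n)}\circ\dots\circ e^{t_1\beta_{r_j}(v_1)}(x_j).
\]
On each ball $\{|t|<b\}$, the map $\Psi_j$ is an embedding for large $j$, and
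\[
\big(r_j\Psi_j^*X,\ \Psi_j^*\mu/\Lambda(x_j,r_j)\big)\to(Y,\mu_\hh)\quad\text{in }C^\infty .
\]
Moreover $\sfd(x_j,\Psi_j(t))\le Cr_j(|t|+|t|^{1/s})$, where $C$ depends only on $(M,X)$.
\end{lemma}

\begin{proof}
The last assertion follows from Theorem \ref{thm:nsw}(ii). For the others it suffices to argue along subsequences. Fix $R\ge1$, large in terms of $b$, and let $\Phi_j=\Phi_{x_j,Rr_j}$. By Theorem \ref{thm:nsw}(iii), along a subsequence the fields
\[
\Phi_j^*\beta_{r_j}(e_a)=R^{-d_a}\Phi_j^*\beta_{Rr_j}(e_a)
\]
converge in $C^\infty_{\rm loc}(\mathbb B)$ to fields $\widetilde Y(e_a)$. These have size $O(1/R)$ and span every tangent space. We may also assume that $\Phi_j^*\mu/\Lambda(x_j,r_j)$ converges to a smooth positive measure $\widetilde\mu$.

A bracket of length $s+1$ of the $X_i$ equals $\sum c_aX_a$ with $c_a\in C^\infty(M)$. The same bracket of the $rX_i$ is $\sum r^{s+1-d_a}c_a\beta_r(e_a)$, and its pull-back tends to zero. Hence $\widetilde Y$ is a Lie algebra homomorphism on $\ff$. Its isotropy algebra at $0$ contains $\hh$ and has codimension $n$, so it equals $\hh$. In particular $\hh$ is a subalgebra.

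The fields $(\widetilde Y(v),Y(v))$ form a finite-dimensional Lie algebra on $\mathbb B\times C_\hh$. By the orbit theorem \cite{Su}, their orbit through $(0,o)$ is an immersed submanifold whose tangent spaces they span. It has dimension $n$, because the isotropy algebra at $(0,o)$ is $\hh$. Its projections to both factors are therefore local diffeomorphisms.

The segment from $0$ to $y\in\mathbb B$ solves $\dot c=\widetilde Y(v(\tau,y))(c)$ for some control $v$ that is smooth in $(\tau,y)$. The equation $\dot z=Y(v(\tau,y))(z)$, $z(0)=o$, has a solution on the whole time interval, since it can be solved on the group. So the segment lifts to the orbit, and the endpoints of these lifts form a smooth section over $\mathbb B$. Its second component is a local diffeomorphism $\Theta:\mathbb B\to C_\hh$, with $\Theta(0)=o$, that carries $\widetilde Y(v)$ to $Y(v)$.

For $R$ large, the flows defining $\Phi_j^{-1}\circ\Psi_j$ on $\{|t|\le2b\}$ stay in $\frac12\mathbb B$. Hence these maps converge smoothly to the map $\widetilde\Psi$ built from the flows of the $\widetilde Y(v_i)$. By construction $\Theta\circ\widetilde\Psi$ is the identity. Thus $\widetilde\Psi$ is an embedding and $\widetilde\Psi^*\widetilde Y(v)=Y(v)$. This proves the assertions on $\Psi_j$ and on the fields.

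Finally, $\operatorname{div}_\mu(r_jX_i)=O(r_j)$, so $\widetilde\Psi^*\widetilde\mu$ is invariant under the fields $Y_i$. It is then a constant multiple of $\mu_\hh$, and the normalization at $o$ shows that the constant is $1$.
\end{proof}

The operator $L_\hh$ of $(Y,\mu_\hh)$ is essentially self-adjoint on $C_c^\infty(C_\hh)$, because the cone is complete \cite{Str}. Let $\kappa(\hh)>0$ be the value of its heat kernel at time $1$ at $(o,o)$.

\begin{lemma}\label{lem:heat}
In Lemma \ref{lem:blow}, suppose that the $x_j$ stay in a compact subset of $\Omega$. Then $\Lambda(x_j,r_j)\,\sfp_{r_j^2}(x_j,x_j)\to\kappa(\hh)$.
\end{lemma}

\begin{proof}
Choose balls $U_j$ exhausting $C_\hh$ so slowly that $\Psi_j$ embeds $U_j$ in $\Omega$. Let $J_j:L^2(C_\hh)\to L^2(\Omega)$ be restriction to $U_j$, followed by the isometric transport by $\Psi_j$. By Lemma \ref{lem:blow},
\[
r_j^2LJ_j\varphi-J_jL_\hh\varphi\to0\qquad\text{for }\varphi\in C_c^\infty(C_\hh).
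\]
The functions $g\in C_0([0,\infty))$ for which $g(r_j^2L)J_j-J_jg(L_\hh)\to0$ strongly form a closed algebra. This algebra contains $(1+\cdot)^{-1}$, because $(1+L_\hh)C_c^\infty$ is dense. By the Stone--Weierstrass theorem it contains the exponential. Hence
\[
\langle e^{-r_j^2L}J_j\varphi,J_j\varphi\rangle\to\langle e^{-L_\hh}\varphi,\varphi\rangle .
\]
Take $\varphi\ge0$ of integral one, supported in $\{|t|<b\}$ with $b$ small. By \eqref{eq:diag}, \eqref{eq:holder} and Lemma \ref{lem:blow}, the left side equals $\Lambda(x_j,r_j)\sfp_{r_j^2}(x_j,x_j)+O(b^{\sigma/s})+o(1)$. The right side tends to $\kappa(\hh)$ as $b\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
In a chart, let $A=A(x,r)$ be the matrix of the map $v\mapsto\beta_r(v)(x)$. Then
\[
\frac{d\mu}{\Lambda(x,r)}=\frac{dx}{\sqrt{\det AA^T}},
\]
and the orthogonal projection onto $\hh(x,r)$ is $\mathrm{Id}-A^T(AA^T)^{-1}A$.

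\smallskip
(i) Let $\varphi$ be a polynomial in the entries of this projection. Such functions are dense in $C(\Gr)$. Given $\eps$, take $K$ as in \eqref{eq:tight} and enlarge it to a finite union of closed analytic coordinate balls in $\Omega$. Then $K$ is a finite disjoint union of semianalytic sets, each relatively compact in a chart. Hence
\[
I_\varphi(r)=\int_K\varphi(\hh(x,r))\,\frac{d\mu(x)}{\Lambda(x,r)},\qquad 0<r<1,
\]
is a finite sum of parameter integrals of globally subanalytic functions.

Such integrals are polynomials in globally subanalytic functions and their logarithms \cite{CLR,CM}. They are therefore definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{DMM}. The bounded function $I_\varphi/I_1$ is then monotone near $0$, and so it has a limit. For small $r$ it differs from $\int\varphi\,d\pi_r$ by at most $2\eps\sup|\varphi|$. Since $\eps$ is arbitrary, $\int\varphi\,d\pi_r$ converges.

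\smallskip
(ii) Let $\Delta_\rho=\operatorname{diag}(\rho^{d_a})$. Then
\[
\frac{\Lambda(x,r)^2}{\Lambda(x,\rho r)^2}=\frac{\det AA^T}{\det A\Delta_\rho^2A^T},
\]
which is a positive continuous function of $\ker A=\hh(x,r)$. By (i), $I(\rho r)/I(r)$ has a positive limit. This limit is multiplicative and monotone in $\rho$, so it equals $\rho^{-\gamma}$ for some $\gamma$. We have $\gamma\ge n$, since $\Lambda(x,\rho r)\le\rho^n\Lambda(x,r)$ for $\rho\le1$.

\smallskip
(iii) Take $\eps\in(0,1)$ and $K$ as in \eqref{eq:tight}. The limits of sequences $\hh(x_j,r_j)$, with $x_j\in K$ and $r_j\to0$, form a compact subset of $\Gr$. By Lemma \ref{lem:heat} and a diagonal argument, $\kappa$ is continuous on this set. It is bounded there by the constant $C$ of \eqref{eq:diag}. Extend it to a continuous function $\kappa_K:\Gr\to(0,C]$. Lemma \ref{lem:heat} and compactness give
\[
\sup_{x\in K}\big|\Lambda(x,r)\sfp_{r^2}(x,x)-\kappa_K(\hh(x,r))\big|\to0 .
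\]
So, as $r\to0$, every limit point of $\Tr e^{-r^2L}/I(r)$ lies within $C\eps$ of $\int\kappa_K\,d\pi$ and is at least $(1-\eps)\min\kappa_K$. Hence this ratio has a finite positive limit. By (ii), Karamata's Tauberian theorem \cite[Theorem 1.7.1]{BGT} applies and gives (iii).
\end{proof}

\section{Proof of the main theorems}\label{sec:final}

It remains to add up the local deficits. The next statement is a refinement of Courant's argument.

\begin{prop}\label{prop:count}
Let $\eta<1$. Suppose that $\Omega$ contains $b$ pairwise disjoint open sets, each with a $(\lambda,\eta)$-cell. Then every eigenfunction of eigenvalue $\lambda$ has at most $N(\lambda/(1-\eta))-b$ nodal domains.
\end{prop}

\begin{proof}
Let $(\chi_i,F_i)$ be the cell in $O_i$. Extend $\chi_i$ by $1$ and put $\chi=\prod_i\chi_i$. Take any $\nu$ nodal domains of the eigenfunction $u$, with $\nu$ finite. Discard each domain $A$ for which some $A\cap O_i$ is exceptional. This removes at most $\sum_i(\dim F_i-1)$ domains. Summing over $i$, we see that each remaining $A$ satisfies
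\[
\int_A\big(\lambda^{-1}|X\chi|^2+1-\chi^2\big)u^2\,d\mu\le\eta\|u_A\|^2 .
\]
Thus $\|\chi u_A\|^2\ge(1-\eta)\|u_A\|^2>0$. By Lemma \ref{lem:nodal},
\[
\E(\chi u_A)\le\lambda\|\chi u_A\|^2+\eta\lambda\|u_A\|^2\le\frac\lambda{1-\eta}\|\chi u_A\|^2 .
\]
The functions $\chi u_A$ and the spaces $F_i$ are mutually orthogonal, both in $L^2$ and for $\E$. Together they span a subspace of the form domain of dimension at least $\nu+b$. The min-max principle gives $\nu+b\le N(\lambda/(1-\eta))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\pi$ and $\gamma$ be as in Theorem \ref{thm:cones}. Call a ball $B(x,r)\subset M$ \emph{$\rho$-good} if it has a $((\rho r)^{-2},\rho^{\gamma+1})$-cell. Let $\mathcal U_\rho$ be the set of $\hh\in\Gr$ for which there are an open neighbourhood $\mathcal N$ and a number $r_1>0$ such that
\[
r<r_1,\quad\hh(x,r)\in\mathcal N\qquad\Longrightarrow\qquad B(x,r)\text{ is $\rho$-good}.
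\]
The set $\mathcal U_\rho$ is open.

We claim that each $\hh$ belongs to $\mathcal U_\rho$ for all small $\rho$. If $\hh\notin\mathcal U_\rho$, there are balls $B(x_j,r_j)$ that are not $\rho$-good, with $r_j\to0$ and $\hh(x_j,r_j)\to\hh$. Lemma \ref{lem:blow} applies. It gives a ball $O\subset C_\hh$, independent of the sequence, with $\Psi_j(O)\subset B(x_j,r_j)$. Apply Theorem \ref{thm:cells} to $(Y,\mu_\hh)$ on $O$, with $\Gamma=\gamma+1$. It forces $\rho\ge\rho_0$, where $\rho_0>0$ depends only on $\hh$. This proves the claim. By Fatou's lemma, $\pi(\mathcal U_\rho)>3/4$ for arbitrarily small values of $\rho$.

Fix such a $\rho<1$. Choose a compact subset of $\mathcal U_\rho$ of measure greater than $3/4$, and cover it by finitely many of the neighbourhoods $\mathcal N$. By Theorem \ref{thm:cones}(i), their union has $\pi_r$-measure greater than $3/4$ for small $r$. Now use tightness with $\eps=1/4$. For all small $r$ we obtain a set $S_r$ such that every $B(x,r)$ with $x\in S_r$ is $\rho$-good and contained in $\Omega$, and
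\[
\int_{S_r}\frac{d\mu(x)}{\Lambda(x,r)}\ge\frac{I(r)}2 .
\]
By doubling, the integral of $1/\Lambda(\cdot,r)$ over a ball of radius $2r$ is bounded. A maximal $2r$-separated subset of $S_r$ therefore gives at least $c_1I(r)$ disjoint $\rho$-good balls in $\Omega$, where $c_1>0$ does not depend on $\rho$.

Take $r=\rho^{-1}\lambda_k^{-1/2}$. By Theorem \ref{thm:cones}, the number of these balls is at least $(c_2\rho^\gamma+o(1))N(\lambda_k)$, where $c_2>0$ does not depend on $\rho$. The same theorem gives $N(a\lambda)/N(\lambda)\to a^{\gamma/2}$ for each $a>0$. Since $N(a\lambda_k)<k\le N(\lambda_k)$ for $a<1$ and large $k$, it follows that $N(\lambda_k)/k\to1$. Proposition \ref{prop:count} now yields
\begin{equation}\label{eq:end}
\limsup_{k\to\infty}\frac{\nu_k}k\le(1-\rho^{\gamma+1})^{-\gamma/2}-c_2\rho^\gamma .
\end{equation}
The right side is less than $1$ when $\rho$ is small enough.
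\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Condition \eqref{eq:tight} holds with $K=\Omega=M$, so Theorem \ref{thm:main} applies.
\end{proof}

For general $\alpha$ the Baouendi--Grushin fields are not smooth on $\Sigma$. Their exact scaling takes the place of Section \ref{sec:cones}.

\begin{proof}[Proof of Theorem \ref{thm:grushin}]
Put $n=n_1+n_2$ and $\gamma=n_2(\alpha+1)$.

\smallskip
(i) Eigenfunctions are continuous, and their restrictions to nodal domains lie in the form domain \cite[Section 3.1]{FH2}. So Proposition \ref{prop:count} holds, with the same proof, for open sets disjoint from $\Sigma$.

The heat kernel of $L_\alpha$ on $\R^n$ satisfies two-sided Gaussian bounds for the control distance, and the ball of radius $r$ at $(x,y)$ has volume comparable to $r^n(r+|x|)^{\alpha n_2}$ \cite{RS}. By scaling, its diagonal value at time $r^2$ is
\[
r^{-n_1-\gamma}\kappa(x/r),\qquad\text{where }\kappa(x)\asymp(1+|x|)^{-\alpha n_2}.
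\]
The Dirichlet kernel is smaller. By the Gaussian upper bound and the Dynkin--Hunt formula, the difference is $O(1)$ on compact subsets of $\Omega$.

Let $g(r)=\int_{|x|<1/r}\kappa\,dx$. If $\alpha n_2>n_1$, then $g$ has a positive limit at $0$. If $\alpha n_2=n_1$, then $g(r)\asymp\log(1/r)$ and $g(\rho r)-g(r)$ is bounded for fixed $\rho$. In both cases $g$ is slowly varying, and the measures $g(r)^{-1}r^{-n_1}\kappa(x/r)\,dx\,dy$ converge vaguely to the Lebesgue measure on $\Sigma$. Since $\partial\Omega\cap\Sigma$ is a null set,
\[
\Tr e^{-r^2L_\alpha}\sim|\Omega\cap\Sigma|\,r^{-\gamma}g(r).
\]
The same convergence shows that $\Omega$ is tight. Karamata's theorem gives $N(r^{-2})\sim c\,r^{-\gamma}g(r)$ with $c>0$.

We now apply Lemma \ref{lem:cell} with $G=\R^n$. Fix $D\ge\max(D_0,1)$. In the coordinates $x=x_0+rx'$, $y=y_0+r|x_0|^\alpha y'$, the fields $r\partial_x$ and $r|x|^\alpha\partial_y$ become
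\[
\partial_{x'},\qquad\big(|x_0+rx'|/|x_0|\big)^\alpha\,\partial_{y'} .
\]
This structure is $\eps_0$-close to $\R^n$ on $O_D$ when $|x_0|\ge4C_3Dr$, where $C_3\ge1$ does not depend on $D$ or $r$. In that case the box $\{|x-x_0|<2Dr,\ |y-y_0|<2Dr|x_0|^\alpha\}$ has an $(r^{-2},8e^{-cD})$-cell.

Since $\Omega$ meets $\Sigma$, it contains a set $\{|x|<2a,\ |y-\bar y|<2a\}$. Let $x_0$ range over the points of $4Dr\Z^{n_1}$ with $4C_3Dr\le|x_0|\le a$. For each $x_0$, let $y_0$ range over a cubic lattice of mesh $4Dr|x_0|^\alpha$ in $\{|y-\bar y|\le a\}$. For small $r$ the boxes are disjoint and lie in $\Omega$. Their number is at least
\[
c'(Dr)^{-\gamma}\sum_{\substack{z\in\Z^{n_1}\\ C_3\le|z|\le a/(4Dr)}}|z|^{-\alpha n_2}\ \ge\ c''(Dr)^{-\gamma}g(Dr)\ \ge\ c_2D^{-\gamma}N(r^{-2}),
\]
with constants independent of $D$. For large $D$ we have $8e^{-cD}\le D^{-\gamma-1}$. Taking $r=\lambda_k^{-1/2}$, we obtain \eqref{eq:end} with $\rho=1/D$, and (i) follows.

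\smallskip
(ii) Let $E_1<E_2\le\dots$ be the eigenvalues of $-\Delta+|x|^{2\alpha}$ on $\R^{n_1}$. The eigenvalues of $L_\alpha$ are the Dirichlet eigenvalues $\lambda_{i,j}$ of $-\Delta+j^2|x|^{2\alpha}$ on the unit ball, for $i,j\ge1$. By scaling and domain monotonicity,
\[
\lambda_{i,j}\ge E_i\,j^{2/(\alpha+1)},\qquad\lambda_{1,j}\sim E_1\,j^{2/(\alpha+1)}\quad\text{as }j\to\infty .
\]
Hence $N(\lambda_{1,j})\le(1+o(1))\,j\sum_i(E_1/E_i)^{(\alpha+1)/2}$. The eigenvalue $\lambda_{1,j}$ has an eigenfunction $\varphi(x)\sin(jy)$ with $\varphi>0$, which has $j$ nodal domains. Therefore
\[
\limsup_{k\to\infty}\frac{\nu_k}k\ge\Big(\sum_{i\ge1}(E_1/E_i)^{(\alpha+1)/2}\Big)^{-1}.
\]
As $\alpha\to\infty$, each $E_i$ tends to the $i$-th Dirichlet eigenvalue of the unit ball, and the first of these is simple. Moreover $|x|^{2\alpha}\ge|x|^2-1$, so $E_i\ge c\,i^{1/n_1}-1$ uniformly in $\alpha\ge1$. By dominated convergence the sum tends to $1$. Together with (i), this proves (ii).

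\smallskip
(iii) Let $\omega_r=(r,2r)^{n_1}\times(0,r^{\alpha+1})^{n_2}$. Its first Dirichlet eigenvalue is $Er^{-2}$, where $E$ does not depend on $r$. Let $\Omega_r$ be a union of $\lfloor r^{-\alpha-1}\rfloor^{n_2}$ disjoint $y$-translates of $\omega_r$ inside $\{y\in(0,1)^{n_2}\}$. Put $\Omega=\bigcup_i\Omega_{r_i}$, where $r_1=1$ and $r_{i+1}\le r_i/2$.

The eigenvalue $Er_i^{-2}$ has an eigenfunction with $\lfloor r_i^{-\alpha-1}\rfloor^{n_2}\asymp r_i^{-\gamma}$ nodal domains. All smaller eigenvalues come from $\Omega_{r_1},\dots,\Omega_{r_{i-1}}$, where $L_\alpha$ is uniformly elliptic. There are at most $C_ir_i^{-n}$ of them, with $C_i$ depending only on $r_1,\dots,r_{i-1}$. Since $\gamma>n$, we can choose the $r_i$ inductively so that $C_ir_i^{\gamma-n}\to0$. Then $\nu_k/k\to\infty$ along the least indices $k$ of these eigenvalues.
\end{proof}

\end{document}
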